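\pdfoutput=1
\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\hypersetup{colorlinks=true}
\usepackage[totalwidth=480pt, totalheight=680pt]{geometry}

\title{Fully Faithful Functors and Conic Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Db}{D^b_{coh}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
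\DeclareMathOperator{\at}{at}

\begin{document}

\maketitle

\begin{abstract}
Let $Y$ be a smooth complex projective variety of dimension $n+1$. If $Y$ has a nonzero holomorphic $n$-form, we show that every semiorthogonal decomposition of $\Db(Y)$ into two components of full support is generically the standard decomposition of a conic bundle. We deduce that a fully faithful embedding $\Db(X)\subset \Db(Y)$ with $\dim(X)=n$ and $p_g(X)>0$ forces $Y$ to be birational to a conic bundle, whose base is $X$ when $X$ is of general type. We also determine which threefolds admit, up to birational equivalence, a decomposition with two components of full support.
\end{abstract}

Olander proved in \cite{Ola} that a fully faithful functor $\Db(X)\to\Db(Y)$ between smooth proper varieties can exist only if $\dim(X)\le\dim(Y)$. We ask what else such a functor says about $Y$. When the dimensions agree, Li, Lin and Zhao show that $Y$ is birational to $X$ under positivity assumptions on $\omega_X$ \cite[Corollary 3.2]{LLZ}. When they differ by two or more, the blow-up formula shows that the birational class of $Y$ is arbitrary. Theorem \ref{thm-main} treats the case in between when $p_g(X)>0$. For $X$ of general type with $p_g(X)>0$, it completes the list of birational classes in which $\Db(X)$ can be embedded (Corollary \ref{cor-hosts}).

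The main step is Theorem \ref{thm-sod}, which constructs rational curves from an arbitrary semiorthogonal decomposition. Kawatani and Okawa \cite{KO} showed that a form of top degree forces one component of any decomposition onto a proper closed subset, and Lin \cite{Lin} allowed the form to be twisted by $\Pic^0$. Theorem \ref{thm-sod} says that a form of degree one less does the same, with conic bundles as the only exception. For surfaces such forms come from the Albanese variety, and one has the stronger results of Pirozhkov \cite{Pir} and Okawa \cite{Oka}. We know of no earlier result of this kind in higher dimension, where the Albanese variety may be trivial.

We work over $\mathbf{C}$. Varieties are smooth and projective unless they are introduced as open subsets, and functors are exact, linear and derived. In a semiorthogonal decomposition $\Db(Y)=\langle\cA,\cB\rangle$ we have $\Hom(\cB,\cA)=0$. The \emph{support} of $\cA$ is the union of the supports of its objects. It equals the support of a single object, the projection of a generator of $\Db(Y)$, so it is closed. We call it \emph{full} if it is all of $Y$. Our proofs use the following natural transformations.

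\begin{definition}
For a line bundle $M$ on $Y$, put $K(M)=\Ext^1_{Y\times Y}(\cO_\Delta,\Delta_*M)$. An element $\alpha\in K(M)$ gives morphisms $\alpha_E:E\to E\otimes M[1]$, natural in $E\in\Db(Y)$. We say that $\alpha$ \emph{kills} $E$ if $\alpha_E=0$, and that it kills a subcategory if it kills each of its objects.
\end{definition}

The local-to-global sequence for $\Ext$ is split by the first infinitesimal neighbourhood of the diagonal. This gives
\begin{equation}
\label{eq-K}
K(M)=H^1(Y,M)\oplus H^0(Y,T_Y\otimes M),\qquad (\eta,v)_E=\id_E\otimes\eta+(\id_E\otimes v)\circ\at(E),
\end{equation}
where $\at(E):E\to E\otimes\Omega_Y[1]$ is the Atiyah class. We view $v$ both as a map $\Omega_Y\to M$ and as a derivation $\cO_Y\to M$. It is \emph{tangent} to a closed subset with radical ideal $I$ if $v(I)\subset IM$. For a point $y$ this means $v(y)=0$.

For trivial $L$, the first lemma is a form of Kuznetsov's additivity of Hochschild homology \cite{Kuz09}.

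\begin{lemma}
\label{lemma-split}
Let $\Db(Y)=\langle\cA,\cB\rangle$ and let $M=\omega_Y\otimes L$ with $L\in\Pic^0(Y)$. Every $\alpha\in\Ext^k(\cO_\Delta,\Delta_*M)$ is a sum $\alpha'+\alpha''$, where $\alpha'$ acts by zero on $\cB$ and $\alpha''$ acts by zero on $\cA$.
\end{lemma}

\begin{proof}
By \cite[Theorem 7.1]{Kuz11} there is a triangle of kernels $Q\to\cO_\Delta\to P$, where $P$ and $Q$ give the projections to $\cA$ and $\cB$. Write $MP$ and $MQ$ for these kernels followed by $-\otimes M$. Kernels have left and right adjoint kernels \cite{CW}, so
$$
\Ext^*(Q,MP)=\Ext^*(\cO_\Delta,MP\circ Q^{l}),\qquad \Ext^*(P,MQ)=\Ext^*(\cO_\Delta,P^{r}\circ MQ).
$$
Since $Q$ vanishes on $\cA$, its left adjoint $Q^l$ takes values in ${}^\perp\cA=\cB$, on which $P$ vanishes. By \cite[Theorem 1.4]{KO}, semiorthogonal components are invariant under $\Pic^0(Y)$. Thus $\cB\otimes L=\cB$, and Serre duality gives $\Hom(\cA,\cB\otimes M)=0$. So $MP\circ Q^l$ and $P^r\circ MQ$ induce the zero functor, hence are zero, and both displayed groups vanish.

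It follows that the maps
$$
\Ext^k(P,\Delta_*M)\to\Ext^k(P,MP)\to\Ext^k(\cO_\Delta,MP)
$$
are bijective. So some $\alpha'$ which factors through $P$ has the same image as $\alpha$ in the last group. Then $\alpha''=\alpha-\alpha'$ factors through $MQ[k]$. As $P$ vanishes on $\cB$ and $Q$ on $\cA$, we are done.
\end{proof}

A section of $M$ which acts by zero on an object of full support is zero. So the case $k=0$ recovers the following consequence of \cite{KO, Lin}:
\begin{equation}
\label{eq-KO}
\text{if $\cA$ and $\cB$ both have full support, then $H^0(Y,\omega_Y\otimes L)=0$ for all $L\in\Pic^0(Y)$.}
\end{equation}
The case $k=1$ is useful because vanishing in degree one still passes to cohomology sheaves.

\begin{lemma}
\label{lemma-sheaves}
Let $M$ be any line bundle on $Y$, and suppose that $\alpha=(\eta,v)\in K(M)$ kills $E$.
\begin{enumerate}
\item[(a)] The class $\alpha$ kills every cohomology sheaf of $E$.
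\item[(b)] The field $v$ is tangent to $\Supp(E)$.
\item[(c)] If $v=0$ and $\Supp(E)=Y$, then $\eta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) it suffices to treat $H=\mathcal{H}^0(E)$. The composite $\tau_{\le0}E\to H\to\tau_{\ge0}E$ factors through $E$. By naturality, $\alpha_H$ therefore goes to zero under
$$
\Hom(H,H\otimes M[1])\to\Hom(\tau_{\le0}E,H\otimes M[1])\to\Hom(\tau_{\le0}E,\tau_{\ge0}E\otimes M[1]).
$$
The first map is injective because $\Hom(\tau_{\le-1}E,H\otimes M)=0$. The second is injective because $\Hom(\tau_{\le0}E,\tau_{\ge1}E\otimes M)=0$.

For (b), let $H$ be a cohomology sheaf and restrict to an affine open on which $M$ is trivial. There $\eta=0$, so (a) says that there is a $\mathbf{C}$-linear map $\nabla:H\to H$ with $\nabla(fs)=f\nabla(s)+v(f)s$. Hence $v$ preserves the annihilator of $H$. In characteristic zero it then preserves the radical of the annihilator as well.

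For (c), choose a cohomology sheaf $H$ of rank $r>0$. By (a) we have $\id_H\otimes\eta=0$, and the trace of this class is $r\eta$.
\end{proof}

We first consider decompositions in which one component has small support.

\begin{prop}
\label{prop-small}
Suppose that one component of $\Db(Y)=\langle\cA,\cB\rangle$ has support $W\ne Y$. Let $M=\omega_Y\otimes L$ with $L\in\Pic^0(Y)$. Then every element of $K(M)$ kills that component, and every section of $T_Y\otimes M$ is tangent to $W$.
\end{prop}

\begin{proof}
Say $W=\Supp(\cB)$; the other case is the same. For $y\notin W$ we have $\cO_y\in\cB^\perp=\cA$, so $\cA$ has full support. If $(\eta,v)$ kills $\cA$, then $v$ vanishes outside $W$ by Lemma \ref{lemma-sheaves}(b). So $v=0$, and $\eta=0$ by Lemma \ref{lemma-sheaves}(c). Lemma \ref{lemma-split} now shows that all of $K(M)$ kills $\cB$. The last assertion follows from Lemma \ref{lemma-sheaves}(b).
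\end{proof}

Rational curves will come from varying the extension class in the decomposition of a skyscraper sheaf. We omit shifts of morphisms from the notation.

\begin{lemma}
\label{lemma-curve}
Let $\Db(Y)=\langle\cA,\cB\rangle$, let $y\in Y$, and let
$$
B\xrightarrow{b}\cO_y\xrightarrow{a}A\xrightarrow{e}B[1]
$$
be the triangle with $A\in\cA$ and $B\in\cB$. Suppose that a nonzero $u\in\Ext^1(\cO_y,\cO_y)$ satisfies $ub=0$ and $au=0$. Then a rational curve passes through $y$.
\end{lemma}

\begin{proof}
Since $ub=0$, we can write $u=u'a$ with $u':A\to\cO_y[1]$. By semiorthogonality the map $\Hom(A,A[1])\to\Hom(\cO_y,A[1])$ is injective, so $au'a=0$ implies $au'=0$. Thus $u=b\xi a$ for some $\xi:A\to B[1]$.

Pull $A$ and $B$ back to $\mathbf{A}^1\times Y$ and put $\mathcal{E}=\mathrm{Cone}(e+t\xi)[-1]$, where $t$ is the coordinate on $\mathbf{A}^1$. The derived fibre $\mathcal{E}_0$ is $\cO_y$. Since $Y$ is proper, $\mathcal{E}$ is a flat family of sheaves of length one over an open neighbourhood $T$ of $0$ (cf.\ \cite[Lemma 3.31]{Huy}). We obtain a morphism $c:T\to Y$ with $c(0)=y$ and $\mathcal{E}_t\cong\cO_{c(t)}$. It remains to show that $c$ is not constant.

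Suppose it is. By uniqueness of the decomposition triangle of $\cO_y$, for every $t\in T$ the class $e+t\xi$ lies in the orbit of $e$ under the algebraic group $\Aut(A)\times\Aut(B)$. Hence $\xi$ is tangent to this orbit at $e$. In characteristic zero the tangent space to an orbit is the image of the Lie algebra, so $\xi=he+eg$ with $g\in\End(A)$ and $h\in\End(B)$. But $ea=0$ and $be=0$, so $u=b\xi a=0$, a contradiction.
\end{proof}

\begin{thm}
\label{thm-sod}
Let $\dim(Y)=n+1\ge2$, and assume $H^0(Y,\Omega^n_Y\otimes L)\ne0$ for some $L\in\Pic^0(Y)$. Let $\Db(Y)=\langle\cA,\cB\rangle$, where both components have full support. Then there are a dense open $Y^\circ\subset Y$, a smooth proper morphism $\pi:Y^\circ\to Z^\circ$ with fibres $\mathbf{P}^1$, and an integer $m$, such that for every fibre $i:C\to Y$:
\begin{enumerate}
\item[(a)] $i^*E$ is a sum of shifts of $\cO_C(m)$ if $E\in\cA$, and a sum of shifts of $\cO_C(m+1)$ if $E\in\cB$;
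\item[(b)] $i_*\cO_C(m)\in\cA$ and $i_*\cO_C(m+1)\in\cB$.
\end{enumerate}
In particular, $Y$ is birational to a conic bundle.
\end{thm}

\begin{proof}
Put $M=\omega_Y\otimes L$, so that $T_Y\otimes M\cong\Omega^n_Y\otimes L$. The bundle $L$ is unitary flat, so hard Lefschetz gives $H^0(\Omega_Y^n\otimes L)\cong H^1(M)$. Thus the two summands of $K(M)$ in (\ref{eq-K}) have the same dimension $h>0$.

Let $N_{\cA},N_{\cB}\subset K(M)$ be the subspaces which kill $\cA$ and $\cB$ respectively. By Lemma \ref{lemma-sheaves}(c), each projects injectively to $H^0(T_Y\otimes M)$. By Lemma \ref{lemma-split}, their sum has dimension $2h$. So both projections are bijective. Fixing a nonzero $v\in H^0(T_Y\otimes M)$, we obtain classes
$$
\alpha=(\eta,v)\ \text{ killing }\cA,\qquad \beta=(\eta',v)\ \text{ killing }\cB,
$$
with the same second component.

Let $y$ be a point with $v(y)\ne0$. A trivialization of $M$ near $y$ identifies $-\otimes M$ with the identity on complexes supported at $y$. The classes $\eta$ and $\eta'$ vanish near $y$, so $\alpha$ and $\beta$ act on $\cO_y$ by the same element $u\in\Ext^1(\cO_y,\cO_y)$. It is nonzero by Lemma \ref{lemma-sheaves}(b). In the notation of Lemma \ref{lemma-curve}, naturality gives
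$$
\beta_{\cO_y}\circ b=(b\otimes M)\circ\beta_B=0,\qquad (a\otimes M)\circ\alpha_{\cO_y}=\alpha_A\circ a=0.
$$
The first equation says $ub=0$. The second, tensored with $M^{-1}$, says $au=0$. So a rational curve passes through $y$, and $Y$ is uniruled.

Represent the maximal rationally connected fibration of $Y$ by a smooth proper morphism $\pi:Y^\circ\to Z^\circ$ \cite[IV.5]{Kol96}. Its fibres $C$ are rationally connected of some dimension $d\ge1$ and have trivial normal bundle. So $M|_C\cong\omega_C$, and there is an exact sequence
$$
0\to T_C\otimes\omega_C\to(T_Y\otimes M)|_C\to\omega_C^{\oplus(n+1-d)}\to0.
$$
There are no holomorphic forms of positive degree on $C$. Hence every section of $T_Y\otimes M$ restricts to a section of $T_C\otimes\omega_C=\Omega_C^{d-1}$, and since $v\ne0$ we get $d=1$. Shrink $Z^\circ$ so that $v$ is nonzero on every fibre. Then $v|_C:\Omega_Y|_C\to M|_C$ factors through an isomorphism $v_C:\Omega_C\to M|_C$.

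Let $E\in\cA$. By functoriality of the Atiyah class, $i^*(\alpha_E)$ is the action of $(\eta|_C,v_C)$ on $i^*E$, so this action is zero. The complex $i^*E$ is a sum of shifts of line bundles and torsion sheaves. There are no torsion summands, by Lemma \ref{lemma-sheaves}(b) applied on $C$. On $\cO_C(k)$ the action is
$$
\eta|_C+k\cdot v_C\bigl(\at(\cO_C(1))\bigr)\in H^1(C,M|_C)\cong\mathbf{C},
$$
and the coefficient of $k$ is nonzero. So at most one value $k=m$ occurs, and one does occur because $\cA$ has full support. The ratio of the two classes in this formula is a regular function on $Z^\circ$. It takes integer values, so $m$ does not depend on $C$. The same argument with $\beta$ gives an integer $m'$ for $\cB$.

For $E\in\cB$ we have $\Ext^*(E,i_*\cO_C(m'-1))=\Ext^*_C(i^*E,\cO_C(m'-1))=0$. Thus $i_*\cO_C(m'-1)\in\cA$, and restricting this object to $C$ shows that $m'-1=m$. For $E\in\cA$, the space $\Ext^*(i_*\cO_C(m+1),E)$ is Serre dual to $\Ext^*(E,i_*\cO_C(m-1))=0$. Thus $i_*\cO_C(m+1)\in\cB$.
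\end{proof}

\begin{remark}
The degree of the form cannot be lowered. Let $S$ be an Enriques surface and let $p_g(Z)>0$. Then $Y=Z\times S$ has a nonzero form of degree $\dim(Y)-2$ and is not uniruled. Yet the exceptional object $\cO_S$ induces a decomposition of $\Db(Y)$ with two components of full support.
\end{remark}

\begin{cor}
If $\dim(Y)=n+1\ge2$ and $\Omega^n_Y$ is globally generated, then $\Db(Y)$ has no nontrivial semiorthogonal decomposition.
\end{cor}

\begin{proof}
The sections of $T_Y\otimes\omega_Y$ span every tangent space, so they are not all tangent to any nonempty proper closed subset. If both components had full support, then by the proof of Theorem \ref{thm-sod} they would all be tangent to the fibres of $\pi$. So one component has support $W\ne Y$, and $W$ is empty by Proposition \ref{prop-small}.
\end{proof}

In dimension three we obtain a statement with no hypothesis on forms.

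\begin{thm}
\label{thm-threefold}
For a threefold, the following are equivalent.
\begin{enumerate}
\item[(a)] Some birational model $Y$ has a decomposition $\Db(Y)=\langle\cA,\cB\rangle$ in which both components have full support.
\item[(b)] Some birational model $Y$ has a morphism $f:Y\to Z$ with $\dim(Z)<3$ and $\mathbf{R}f_*\cO_Y=\cO_Z$.
\end{enumerate}
\end{thm}

\begin{proof}
Given (b), take $\cB=f^*\Db(Z)$. It contains $\cO_Y$ and no skyscraper sheaf, so both $\cB$ and $\cB^\perp$ have full support.

Assume (a). If $Y$ is uniruled, resolve its maximal rationally connected fibration. By \cite[Theorem 7.1]{Kol86}, a surjective morphism of smooth projective varieties whose general fibre has $H^*(\cO)=\mathbf{C}$ satisfies $\mathbf{R}f_*\cO=\cO$, so (b) holds.

If $Y$ is not uniruled, then (\ref{eq-KO}) and Theorem \ref{thm-sod} show that it has no forms of degree $3$ or $2$ twisted by $\Pic^0(Y)$. By Hodge symmetry,
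$$
H^2(Y,L)=H^3(Y,L)=0\qquad\text{for all }L\in\Pic^0(Y).
$$
If $q=h^1(\cO_Y)$ is zero, take $Z$ to be a point. Otherwise the Albanese image is a curve, since there are no $2$-forms. The Stein factorization gives $f:Y\to Z$ with $Z$ a curve of genus $q$. By the Leray spectral sequence, for all $L\in\Pic^0(Z)$ we have
$$
H^*(Z,R^2f_*\cO_Y\otimes L)=0,\qquad H^1(Z,R^1f_*\cO_Y\otimes L)=0.
$$
Since $\chi(\cO_Y)=1-q=\chi(\cO_Z)$, we get $\chi(R^1f_*\cO_Y)=0$. So all these twists of $R^1f_*\cO_Y$ are acyclic too. The two higher direct images therefore have zero Fourier--Mukai transform on the Jacobian of $Z$, and so they vanish.
\end{proof}

We return to fully faithful functors. Write $S$ for Serre functors.

\begin{prop}
\label{prop-cy}
Let $\dim(Y)=n+1\ge2$. Let $F:\cC\to\Db(Y)$ be a fully faithful dg functor from a smooth proper triangulated dg category. Assume that
\begin{enumerate}
\item[(a)] some morphism of bimodules $\sigma:\id_{\cC}\to S_{\cC}[-n]$ is nonzero on an object $G$, and
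\item[(b)] no nonzero object $G'$ satisfies $S_{\cC}G'\cong G'[n+1]$.
\end{enumerate}
Then the conclusion of Theorem \ref{thm-sod} holds for $\cA=F(\cC)$ and $\cB={}^\perp\cA$.
\end{prop}

\begin{proof}
The adjoints of $F$ satisfy $S_{\cC}F^l\cong F^rS_Y$. Consider
$$
\alpha:\ \id\to FF^l\xrightarrow{\ \sigma\ }FS_{\cC}F^l[-n]\cong FF^rS_Y[-n]\to S_Y[-n].
$$
Dg endofunctors of $\Db(Y)$ are the same as kernels \cite{Toe}, so $\alpha\in K(\omega_Y)$. On $FG$ the first arrow is an isomorphism, and the last arrow induces a bijection on $\Hom(FG,-)$. Hence $\alpha_{FG}\ne0$. By Proposition \ref{prop-small}, $\cA$ has full support. Also $K(\omega_Y)\ne0$, and its two summands have equal dimension, so $H^0(Y,\Omega_Y^n)\ne0$.

If some point $y$ were outside $\Supp(\cB)$, we would have $\cO_y=FG'$ and $S_{\cC}G'\cong F^rS_Y\cO_y\cong G'[n+1]$. This contradicts (b). So $\cB$ has full support and Theorem \ref{thm-sod} applies.
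\end{proof}

The proposition applies to every nonzero Calabi--Yau category of dimension $n$. Here is an example.

\begin{cor}
The Kuznetsov component $\cC$ of a cubic fourfold has a fully faithful dg functor to the derived category of a threefold if and only if $\cC\cong\Db(\Sigma,\gamma)$ as dg categories, for a K3 surface $\Sigma$ and a Brauer class $\gamma$ with $2\gamma=0$.
\end{cor}

\begin{proof}
We have $S_{\cC}\cong[2]$ by \cite{Kuz19}. Given an embedding $F$, Proposition \ref{prop-cy} provides $G\in\cC$ with $FG=i_*\cO_C(m)$. Distinct fibres are disjoint, so $\chi(G,G)=0$. Moreover
$$
\chi(F^l\cO_Y,G)-\chi(F^l\omega_Y^{-1},G)=2.
$$
So the Mukai vector of $G$ is a multiple of a primitive isotropic vector $w$ which pairs to $1$ or $2$ with some object. By \cite[Proposition 33.1 and its proof]{BLMNPS}, for every primitive isotropic $w$ there is a Fourier--Mukai equivalence $\Db(\Sigma,\gamma)\cong\cC$ with a twisted K3 surface, under which skyscraper sheaves have class $w$. Thus there is a $\gamma$-twisted complex of rank $1$ or $2$, and its determinant shows that $2\gamma=0$.

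Conversely, let $2\gamma=0$. Period equals index on a surface \cite{dJ}, so $\gamma$ is the class of a smooth $\mathbf{P}^1$-fibration over $\Sigma$. Its derived category contains $\Db(\Sigma,\gamma)$ by \cite{Ber}.
\end{proof}

To identify the base of the conic bundle we need to control the support of the kernel. Recall that a fully faithful functor $\Db(X)\to\Db(Y)$ is a Fourier--Mukai transform, by Orlov's theorem \cite[Theorem 5.14]{Huy}.

\begin{lemma}
\label{lemma-support}
Let $\dim(X)=n\ge1$, $p_g(X)>0$ and $\dim(Y)\in\{n,n+1\}$. Let $F:\Db(X)\to\Db(Y)$ be fully faithful with kernel $\mathcal{P}$. Then some irreducible component of $\Supp(\mathcal{P})$ dominates both $X$ and $Y$.
\end{lemma}

\begin{proof}
On cohomology, $F$ and $F^l$ act by rational combinations of the classes of irreducible closed subsets $V\subset\Supp(\mathcal{P})$. Factoring the action of $[V]$ through a resolution of the image of $V$ in the source or in the target, we see two things. If $V$ does not dominate the source, which has dimension $d$ say, then $[V]$ annihilates every $H^{d,q}$. If $V$ does not dominate the target, then classes in the image of $[V]$ have no component in any $H^{p,0}$.

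Suppose that no $V$ dominates both factors, and take $0\ne\sigma\in H^{n,0}(X)$. A priori $F(\sigma)\in H^{n,0}(Y)\oplus H^{n+1,1}(Y)$, and the two observations give $F(\sigma)\in H^{n+1,1}(Y)$. This space is zero if $\dim(Y)=n$. If $\dim(Y)=n+1$, the same observations show that $F^lF(\sigma)$ has no component in $H^{n,0}(X)$. Both cases contradict $F^lF(\sigma)=\sigma$.
\end{proof}

We can now prove the theorem on fully faithful functors. The use of bigness in its proof follows Kawamata \cite{Kaw}.

\begin{thm}
\label{thm-main}
Let $\dim(X)=n\ge1$ and $p_g(X)>0$. Let $F:\Db(X)\to\Db(Y)$ be fully faithful, where $\dim(Y)=n+1$. Then $Y$ is birational to a conic bundle, and the image of $F$ contains a line bundle on its general fibre. If $X$ is of general type, then the base of the conic bundle is birational to $X$, and for general $x\in X$ the object $F(\cO_x)$ is a shift of a line bundle on the fibre over $x$.
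\end{thm}

\begin{proof}
A nonzero section of $\omega_X$ gives hypothesis (a) of Proposition \ref{prop-cy}. Hypothesis (b) holds because $G'\otimes\omega_X\cong G'[1]$ is impossible for a nonzero bounded complex. We obtain $\pi:Y^\circ\to Z^\circ$ and $m$ as in Theorem \ref{thm-sod}, which proves the first assertion.

For a fibre $i:C\to Y$, let $G_C\in\Db(X)$ be the object with $FG_C=i_*\cO_C(m)$. By Theorem \ref{thm-sod}(a) we have $F^ri_*\cO_C(m-1)=0$. The sequence $0\to\cO_C(m-2)\to\cO_C(m-1)^{\oplus2}\to\cO_C(m)\to0$ then gives
$$
G_C\otimes\omega_X[n]\cong F^rS_YFG_C\cong F^ri_*\cO_C(m-2)[n+1]\cong G_C[n].
$$
So each cohomology sheaf $H$ of $G_C$ satisfies $H\otimes\omega_X\cong H$. Let $\Gamma\subset\Supp(G_C)$ be an integral curve. Some such $H$ has positive rank on the normalization of $\Gamma$, and comparing degrees there gives $K_X\cdot\Gamma=0$.

Now let $X$ be of general type. Write a positive multiple of $K_X$ as the sum of an ample divisor and an effective divisor $D$. Every curve of canonical degree zero then lies in $D$. By Lemma \ref{lemma-support}, there is a dense open $X^\circ\subset X\setminus D$ such that $\Supp F(\cO_x)$ meets $Y^\circ$ for all $x\in X^\circ$. Fix such an $x$ and a fibre $C$ which meets $\Supp F(\cO_x)$. Then $i^*F(\cO_x)$ is a nonzero sum of shifts of $\cO_C(m)$, so
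$$
\Ext^*(\cO_x,G_C)=\Ext^*_C(i^*F(\cO_x),\cO_C(m))\ne0.
$$
Thus $x\in\Supp(G_C)$. This support contains no curve through $x$, and it is connected because $\End(G_C)=\mathbf{C}$. So it equals $\{x\}$. As $G_C$ also has no negative self-extensions, it is a shift of $\cO_x$ by \cite[Lemma 4.5]{Huy}. Hence $F(\cO_x)$ is a shift of $i_*\cO_C(m)$.

The image of $\Supp(\mathcal{P})\cap(X^\circ\times Y^\circ)$ in $X^\circ\times Z^\circ$ is closed, and we have shown that it maps bijectively to $X^\circ$. It maps injectively to $Z^\circ$, since $C$ determines $\Supp(G_C)=\{x\}$. Both $X^\circ$ and $Z^\circ$ have dimension $n$ and the characteristic is zero, so they are birational.
\end{proof}

\begin{cor}
\label{cor-hosts}
Let $X$ be of general type, with $\dim(X)=n\ge1$ and $p_g(X)>0$. A variety $Y$ has a birational model $Y'$ with a fully faithful functor $\Db(X)\to\Db(Y')$ if and only if one of the following holds:
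\begin{enumerate}
\item[(a)] $Y$ is birational to $X$;
\item[(b)] $Y$ is birational to a conic bundle over $X$;
\item[(c)] $\dim(Y)\ge n+2$.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose that such a functor $F$ exists. Then $\dim(Y)\ge n$ by \cite{Ola}, and Theorem \ref{thm-main} covers $\dim(Y)=n+1$. For $\dim(Y)=n$, compare \cite[Corollary 3.2]{LLZ}. In this case $p_g(Y')>0$, because $F$ is injective on cohomology. The image of $F$ has full support by Lemma \ref{lemma-support}, so by (\ref{eq-KO}) it contains $\cO_y$ for all $y$ in a dense open $Y^\circ$. If $FG=\cO_y$, then $G\otimes\omega_X[n]\cong F^rS_{Y'}\cO_y\cong G[n]$. The rest of the proof of Theorem \ref{thm-main} applies with $\pi=\id_{Y^\circ}$ and gives (a).

Conversely, in cases (a) and (b) some model has a morphism $f:Y'\to X$ whose general fibre is a point or $\mathbf{P}^1$. Then $f^*$ is fully faithful by \cite[Theorem 7.1]{Kol86}. In case (c), the blow-up of $Y$ at a point contains $\mathbf{P}^{n+1}$, and hence a possibly singular hypersurface in $\mathbf{P}^{n+1}$ birational to $X$. After further blow-ups, its strict transform $X'$ is smooth and has a birational morphism to $X$. Let $Y'$ be the blow-up along $X'$, which has codimension at least two. Orlov's blow-up formula \cite[Proposition 11.18]{Huy} gives $\Db(X)\subset\Db(X')\subset\Db(Y')$.
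\end{proof}

\begin{remark}
The proof of Theorem \ref{thm-main} needs a section of $\omega_X$ itself, and a pluricanonical section does not suffice. We do not know whether the theorem holds for varieties of general type with $p_g(X)=0$.
\end{remark}

\end{document}
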